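\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremIntro}{Main Theorem}
\newtheorem*{corollaryIntro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}

\title{On the homotopy type of contact transformation groups\\
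of Legendrian circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the homotopy type of the isotopy class of the contact structure, and of
the components of the contact transformation group, for all Legendrian circle
bundles over closed orientable surfaces and all Legendrian Seifert fibrations
over closed orbifolds of nonpositive Euler characteristic. This extends a
theorem of Giroux and Massot to all homotopy groups and proves the closed case
of a conjecture of Giroux. The method is a descent on the twisting number of
Legendrian fibers which works with any number of parameters.
\end{abstract}

This paper is concerned with closed contact $3$-manifolds $(V,\xi)$ carrying a
Seifert fibration $\pi\colon V\to O$ whose fibers are Legendrian. The base $O$
is a connected surface, or more generally a $2$-orbifold with cone points, and
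need not be orientable. The model is the bundle $T_1^*O$ of cooriented contact
elements. Every other example covers a model (compare \cite{Lutz}): the map
$v\mapsto\pi_*\xi_v$ is a fibered covering $V\to T_1^*O$. Its degree $d$ will be
called the \emph{degree} of $\xi$. If $O$ is orientable, the rotations of
$T_1^*O$ lift to a circle action $R_t$, $t\in\RR/\ZZ$, on $V$, for which
$R_{1/d}$ generates the deck group.

Write $\CS(V)$ for the space of positive cooriented contact structures on $V$,
$\CS_\pi(V)$ for the subspace of those tangent to the fibers, and $\D(V;\xi)$
for the group of diffeomorphisms preserving $\xi$ and its coorientation. When
$O$ is an orientable surface of positive genus, E.~Giroux and P.~Massot
\cite{GM} proved that the loop $(R_t)_*\xi$, $t\in[0,1/d]$, freely generates
$\pi_1(\CS(V),\xi)$, and they computed $\pi_0\D(V;\xi)$. For earlier work on
this loop, see \cite{GG,Bou,GK}. We determine the whole homotopy type.

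\begin{theoremIntro}[Theorem~\ref{thm:main} and Corollary~\ref{cor:circle}]
Let $\pi\colon V\to O$ be a Seifert fibration of a closed oriented
$3$-manifold, with $\chi(O)\le0$. Then the inclusion $\CS_\pi(V)\to\CS(V)$ is a
homotopy equivalence onto a union of components. For $\xi\in\CS_\pi(V)$ of
degree $d$, the component of $\xi$ in $\CS(V)$:
\begin{itemize}
\item is homotopy equivalent to the circle $\{(R_t)_*\xi,\ t\in[0,1/d]\}$ that
it contains, if $O$ is orientable;
\item is contractible otherwise.
\end{itemize}
\end{theoremIntro}

Together with known results on diffeomorphism groups, this gives:

\begin{corollaryIntro}[Corollary~\ref{cor:groups}]
If $\chi(O)<0$, the components of $\D(V;\xi)$ are contractible. Moreover the
lifting homomorphism from the diffeomorphism group of $O$,
\[ \D(O)\to\D(T_1^*O;\xi), \]
is a homotopy equivalence.
\end{corollaryIntro}

For compact orientable surfaces other than the sphere and the torus, the last
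assertion was conjectured by Giroux \cite{Gir01b}. E.~Fern\'andez,
J.~Mart\'inez-Aguinaga and F.~Presas \cite{FMP} proved it when the boundary is
not empty, and Fern\'andez and H.~Min \cite{FM} then treated Legendrian Seifert
fibrations over orientable bases with non-empty boundary. As far as we know,
only the $\pi_0$ statement of \cite{GM} was available for closed surfaces. Our
proof needs no incompressible torus. It shows for instance that, for
$O=\Sph^2(2,3,7)$, the contact transformation group of the Brieskorn sphere
$T_1^*O$ has two components, both contractible. When $O$ is a torus, we obtain
that each component of the space of tight contact structures on $\TT^3$ has the
homotopy type of a circle (Corollary~\ref{cor:torus}).

The sphere carries two Legendrian circle bundles, $\Sph^3$ and
$\RP^3=T_1^*\Sph^2$. The first is covered by the work of Y.~Eliashberg and
N.~Mishachev \cite{EM}. For the second, the contact transformation group was
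known to be connected (M.~Fraser, unpublished, and \cite{Min}). A variant of our
argument gives:

\begin{theoremIntro}[Theorem~\ref{thm:sphere}]
The space of tight contact structures on $\RP^3$ is homotopy equivalent to
$\Sph^2$, and the inclusion $\U(2)/\{\pm1\}\to\D(\RP^3;\xi)$ is a homotopy
equivalence.
\end{theoremIntro}

All closed orientable surfaces are thus accounted for, and the hypothesis
$\chi(O)\le0$ cannot be dropped from the first theorem. We do not treat the
other bases with $\chi(O)>0$, such as $\RP^2$.

The difficulty with a closed base is that spaces of convex tori can be
disconnected \cite[Section~3]{GM}. We avoid tori altogether. Locally in the
parameter, a family of contact structures can be deformed so that some fiber is
Legendrian, with uncontrolled twisting. If this twisting is not maximal, a
Legendrian curve with larger twisting exists in any neighborhood of any system of
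annuli which starts from that fiber and cuts $V$ into solid tori. With $k$
parameters we use $k+1$ disjoint copies of the system, so that the improvements
do not interfere. This step only requires the existence of better curves, and
nothing about the space they form.

For a single contact structure, cutting along annuli issued from a Legendrian
fiber is the classical way to classify tight structures on circle bundles and
Seifert manifolds \cite{Kan,Gir01a,Mas}, and Section~\ref{ss:index} is a form of
that argument. The use of parallel copies of a surface to handle parameters goes
back to Hatcher \cite{Hat}; it has contact versions in Colin's discretization
\cite{Col} and in the microfibration method of \cite{FMP}.
Proposition~\ref{prop:subsurface} is a variant of the results of \cite{FMP,FM}
on bases with boundary. The main new step is the descent of
Proposition~\ref{prop:descent}.

\section{Deforming families of contact structures}\label{sec:families}

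All $3$-manifolds are oriented and all contact structures are positive and
cooriented. Homotopy equivalences are understood in the weak sense. When a family
is said to have some property \emph{near} a compact set, the neighborhood does
not depend on the parameter. Apart from Gray's theorem, the only parametric
result on contact structures that we quote is the following.

\begin{theorem}[\cite{EM,FMP}]\label{thm:input}
Let $\zeta$ be a tight contact structure with convex boundary on a ball or a
solid torus $N$. In the second case, assume that the dividing set of $\del N$
consists of two curves, each meeting a meridian once. Then the space of tight
contact structures on $N$ equal to $\zeta$ near $\del N$ is weakly contractible.
\end{theorem}

Connectedness is classical \cite{Eli,Gir00,Hon}. The ball is the main theorem of
\cite{EM}, and the solid torus is the genus one case of the theorem on standard
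handlebodies in \cite{FMP}. The characteristic foliation of $\del N$ matters only
through its dividing set, see \cite[Proposition~8]{Gir01b}.

In the rest of this section, $\pi\colon V\to O$ is either a Seifert fibration of
a closed manifold or a bundle of compact intervals over a closed surface. In the
latter case, all contact structures agree with a fixed one near $\del V$, and
isotopies are supported in the interior. For $W\subset O$ we put
$V_W=\pi^{-1}(W)$. An isotopy is \emph{over $W$} if it has compact support in
$V_W$. A contact structure is \emph{fibered over $W$} if it is tangent to the
fibers in $V_W$. An isotopy $\varphi_t$ \emph{makes $\eta$ fibered} somewhere if
$(\varphi_1)_*\eta$ is fibered there.

\begin{lemma}\label{lem:patch}
Let $(\xi_s)_{s\in\DD^k}$ be a family of contact structures,
$C\subset\Int\DD^k$ a compact set, and $W_0,\dots,W_k$ disjoint open subsets of
$O$. Suppose given, for each $s\in C$ and $0\le c\le k$, a compact set
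$Y_{s,c}\subset W_c$ and an isotopy $\varphi^{s,c}_t$ over $W_c$ which takes
$\xi_s$ to a structure $\eta_{s,c}$ fibered near $Y_{s,c}$.

Then the family is homotopic, relative to $\del\DD^k$ and with compact support in
$\bigcup V_{W_c}$, to a family $(\xi'_s)$ with the following property. There are
finitely many open sets $U_i$ covering $C$, and pairs $(s_i,c_i)$, such that
$\xi'_s=\eta_{s_i,c_i}$ near the preimage of $Y_{s_i,c_i}$ for all $s\in U_i$.

If the family is fibered near a compact set $Z$ and the isotopies are over
$O\setminus Z$, then the homotopy is fibered near $Z$.
\end{lemma}

\begin{proof}
Choose contact forms $\alpha_s$ depending continuously on $s$. Fix $r\in C$ and
$c$. Let $\rho\colon V\to[0,1]$ have compact support in $V_{W_c}$ and be equal to
$1$ near $(\varphi_1^{r,c})^{-1}(V_{Y_{r,c}})$. For $s$ in a neighborhood $N_r$
of $r$, which we take independent of $c$, the forms
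\[ \alpha_s+t\rho\,(\alpha_r-\alpha_s),\qquad t\in[0,1], \]
are contact. Follow this path, and then push its endpoint by $\varphi^{r,c}_t$.
We get a path $\gamma^{r,c}_s(t)$, $t\in[0,1]$, which starts at $\xi_s$, depends
continuously on $s\in N_r$, is constant outside a compact subset of $V_{W_c}$,
and ends at a structure equal to $\eta_{r,c}$ near the preimage of $Y_{r,c}$.
Under the last hypothesis of the lemma, the whole path is fibered near $Z$.

Take a fine triangulation of $\DD^k$ and consider the open stars of the vertices
of its barycentric subdivision. Color each star by the dimension of the simplex
whose barycenter is its center. Stars of the same color are disjoint. Keeping
those which meet $C$, we obtain open sets $U_i'\subset\Int\DD^k$ covering $C$,
with colors $c_i\in\{0,\dots,k\}$, and with $U'_i\subset N_{s_i}$ for some
$s_i\in C$. Choose functions $\beta_i\colon\DD^k\to[0,1]$ with compact support in
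$U_i'$ and equal to $1$ on open sets $U_i$ which still cover $C$. For
$s\in U'_i$, define the homotopy in $V_{W_{c_i}}$ to be
$\gamma^{s_i,c_i}_s(t\beta_i(s))$, and let it be constant everywhere else. There
is no conflict, since for $i\ne j$ either $U'_i\cap U'_j$ or
$W_{c_i}\cap W_{c_j}$ is empty.
\end{proof}

In both applications we will have an open set $O^\circ\subset O$, a union $\X$ of
components of the space of contact structures, a subspace $\X_*\subset\X$, and an
integer $d\ge1$. Wherever a structure in $\X$ is fibered over an open subset of
$O^\circ$, it will have a \emph{degree}. This is an integer $m\ge d$ which is
locally constant, also in families. We say \emph{minimal} for ``fibered with
degree $d$''. The elements of $\X_*$ will be minimal over $O^\circ$.

\begin{definition}
A \emph{relative family} is a map $(\DD^k,\del\DD^k)\to(\X,\X_*)$, $k\ge0$. A
compact set $Z\subset O^\circ$ is \emph{good} if every relative family which is
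minimal near $Z$ is homotopic to a family in $\X_*$, relative to $\del\DD^k$ and
through families minimal near $Z$.
\end{definition}

After reparametrization, we may always assume that a relative family takes values
in $\X_*$ on an open collar of $\del\DD^k$. Our aim is to show that the empty set
is good, that is, that $\X_*\to\X$ is a homotopy equivalence.

\begin{lemma}\label{lem:nerve}
Let $Z_1,\dots,Z_n\subset O^\circ$ be compact sets containing a compact set $Z$,
and assume that the union of any non-empty collection of the $Z_i$ is good.
Consider a relative family and an open cover $(U_i)$ of $\DD^k$ such that, on
$U_i$, the family is minimal near $Z_i$. Then the family is homotopic to one in
$\X_*$, relative to $\del\DD^k$ and through families minimal near $Z$.
\end{lemma}

\begin{proof}
Triangulate $\DD^k$ so that each closed simplex $\sigma$ lies in some $U_i$, and
let $Z_\sigma$ be the union of the $Z_i$ such that $\sigma\subset U_i$. It is
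good, and $Z_{\sigma'}\supset Z_\sigma$ for every face $\sigma'$ of $\sigma$. By
induction on dimension, we construct over each $\sigma$ a homotopy which is
minimal near $Z_\sigma$ and ends in $\X_*$. We take it constant if
$\sigma\subset\del\DD^k$. For any other simplex, what is already defined on the
disk $\sigma\times\{0\}\cup\del\sigma\times[0,1]$ is a relative family, minimal
near $Z_\sigma$. Goodness of $Z_\sigma$ provides the required extension to
$\sigma\times[0,1]$.
\end{proof}

\begin{proposition}\label{prop:descent}
The inclusion $\X_*\to\X$ is a homotopy equivalence as soon as the following
conditions hold.
\begin{itemize}
\item[(a)] Every non-empty finite subset of $O^\circ$ is good.
\item[(b)] For every $\eta\in\X$ and every non-empty open set $W\subset O^\circ$,
some isotopy over $W$ makes $\eta$ fibered near a point of $W$.
\item[(c)] Given a finite set $J\subset O^\circ$, a point $x\in J$, a
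neighborhood $\Omega$ of $x$ and an integer $k$, there are disjoint open sets
$W_0,\dots,W_k\subset O^\circ\setminus J$ with this property: if $\eta\in\X$ is
fibered over $\Omega$ with degree $m>d$ then, for each $c$, some isotopy over
$W_c$ makes $\eta$ fibered near a point of $W_c$ with degree less than $m$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a relative family taking values in $\X_*$ on a collar $U_0$ of
$\del\DD^k$. A \emph{marking} is a finite list of triples $(U_i,x_i,m_i)$ such
that the $U_i$ form an open cover of $\DD^k$ and, on $U_i$, the family is fibered
with degree $m_i$ near $x_i\in O^\circ$. The points $x_i$ need not be distinct.
All our markings will contain $(U_0,x_0,d)$, where $x_0$ is a fixed point.

Choose $k+1$ disjoint non-empty open subsets of $O^\circ\setminus\{x_0\}$. By (b),
Lemma~\ref{lem:patch} applies with $C=\DD^k\setminus U_0$. It deforms the family
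into one which has a marking.

Suppose that $m=\max m_i$ exceeds $d$, and pick $j$ with $m_j=m$. The compact set
$C=\DD^k\setminus\bigcup_{i\ne j}U_i$ lies in $U_j\cap\Int\DD^k$. Apply (c) to
the set $J$ of all the $x_i$, the point $x_j$, and a neighborhood $\Omega$ over
which $\xi_s$ is fibered with degree $m$ for all $s\in U_j$. Then apply
Lemma~\ref{lem:patch} to $C$ and the resulting sets $W_c$. The deformation is
constant near the fibers over $J$, so the triples with $i\ne j$ remain valid. The
$j$-th triple can now be replaced by finitely many triples of degree less than
$m$.

This lowers the number of triples of degree $m$ by one. After finitely many
steps, all $m_i$ are therefore equal to $d$. By (a), Lemma~\ref{lem:nerve} applies
with $Z_i=\{x_i\}$ and $Z=\emptyset$, and deforms the family into $\X_*$.
\end{proof}

\section{Legendrian Seifert fibrations}\label{sec:seifert}

Throughout this section $V$ is closed and $\chi(O)\le0$. We fix $d\ge1$ and take
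for $O^\circ$ the complement of the cone points, for $\X_*$ the space of
structures in $\CS_\pi(V)$ of degree $d$, and for $\X=\X_d$ the union of the
components of $\CS(V)$ which meet $\X_*$.

\subsection{Degrees and indices}\label{ss:index}

By a \emph{disk} in $O$ we mean a closed disk $D$ containing at most one cone
point, located in its interior. Let $p$ be the order of this point, with $p=1$ if
there is none. The solid torus $N=V_D$ is the quotient of
$\tilde N=\DD^2\times\RR/2\pi\ZZ$, with positive coordinates $(z=x+iy,\theta)$,
by a map
\[ g(z,\theta)=(e^{2i\pi/p}z,\ \theta+2\pi q/p). \]
Where it is fibered, a contact structure lifts to
\begin{equation}\label{eq:phi}
\ker(\cos\phi\,dx+\sin\phi\,dy),\qquad
\del_\theta\phi<0,\quad \phi\circ g=\phi+2\pi/p,
\end{equation}
for a function $\phi$ with values in $\RR/2\pi\ZZ$. Conversely, any such function
defines a fibered contact structure. Its \emph{degree} is the integer $m\ge1$
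such that $\phi$ has degree $-m$ along the fibers. If the structure is fibered
near $\del D$, its \emph{index} on $D$ is the degree $n$ of $\phi$ along
$\del\DD^2\times\{0\}$.

A Legendrian circle isotopic to a regular fiber has a \emph{twisting number}: it
compares the contact framing with the framing of the fiber, transported along the
isotopy. In a fibered region of degree $m$, the fibers have twisting number $-m$.
The first part of the next lemma is \cite[Lemma~3.6]{Gir01a}.

\begin{lemma}\label{lem:bennequin}
Let $\eta\in\X_d$.
\begin{itemize}
\item[(i)] The structure $\eta$ is tight, and the maximal twisting number of a
Legendrian circle isotopic to a regular fiber is $-d$. In particular, all degrees
of $\eta$ are at least $d$, and the spaces $\X_d$, $d\ge1$, are disjoint.
\item[(ii)] If $\eta$ is fibered near the boundary of a disk $D$, its index on
$D$ satisfies $n\le0$.
\end{itemize}
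\end{lemma}

\begin{proof}
The universal orbifold cover of $O$ is a plane, so $V$ is covered by
$\tilde V=\RR^2\times\Sph^1$. A structure $\xi\in\X_*$ lifts to the $d$-fold
fibered cover of $T_1^*\RR^2$. This is isomorphic to $J^1\Sph^1$, the zero
section being a fiber with twisting number $-d$. Any compact subset of
$J^1\Sph^1$ can be shrunk into a standard neighborhood of the Legendrian unknot
with $\mathrm{tb}=-1$ in the standard $\Sph^3$. By Gray's theorem, $\eta$ is
isotopic to some $\xi\in\X_*$. Hence any compact solid torus
$\DD^2\times\Sph^1\subset\tilde V$, with the lift of $\eta$, has a contact
embedding into $\Sph^3$ in which the fibers are unknotted and have pairwise
linking number $d-1$.

Bennequin's theorem \cite{Ben} now shows that $\eta$ is tight. A Legendrian circle
isotopic to a regular fiber, with twisting number $t$, lifts to $\tilde V$ and
gives an unknot with $\mathrm{tb}=t+d-1\le-1$. So $t\le-d$, and equality is
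reached since it is reached for $\xi$.

For (ii), let $m$ be the degree along $\del D$. View $\tilde N$ as a component of
the preimage of $N$ in $\tilde V$, hence as an unknotted solid torus in $\Sph^3$.
On $\del\tilde N$, let $\mu$ be the meridian, $\lambda$ the fiber and
$\lambda_0=\lambda-(d-1)\mu$ the Seifert longitude. The set $\{\phi=\arg z\}$ is
a union of smooth curves along which $\eta$ is tangent to $\del\tilde N$. The
function $\phi-\arg z$ has degree $n-1$ on $\mu$ and $-m$ on $\lambda$, so the
class of each of these curves is proportional to
\[ (n-1)\lambda+m\mu=(n-1)\lambda_0+\bigl((n-1)(d-1)+m\bigr)\mu . \]
If $n\ge1$, such a curve is a Legendrian $(P,Q)$ torus knot with $P\ge0$ and
$Q>0$. Its contact framing is that of the torus, so $\mathrm{tb}=PQ$. This
contradicts Bennequin's inequality $\mathrm{tb}\le PQ-P-Q$.
\end{proof}

\begin{lemma}\label{lem:fill}
Let $D$ be a disk and $(\xi_s)_{s\in\DD^k}$ a family of tight contact structures
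on $N=V_D$. Assume that it is fibered near $\del D$ with degree $m$ and index $0$,
and fibered over $D$ for $s\in\del\DD^k$. Then it is homotopic, relative to
$\del\DD^k$ and to a neighborhood of $\del N$, to a family fibered over $D$.
\end{lemma}

\begin{proof}
We may assume that $\xi_s$ is fibered over $D$ for $s$ near $\del\DD^k$. The
function $\phi_s$ of \eqref{eq:phi} is then defined when $s$ is near $\del\DD^k$
or $z$ is near $\del\DD^2$. Since the index vanishes, we can write
$\phi_s=u_s-m\theta$ with $u_s$ real valued and $\del_\theta u_s<m$. The
difference $u_s\circ g-u_s$ is a constant congruent to $2\pi(1+mq)/p$ modulo
$2\pi$, and it vanishes because $g^p$ is the identity. Thus $u_s$ is
$g$-invariant, and $\phi=-m\theta$ defines a fibered structure $\zeta$ on $N$.

Multiply $u_s$ by a cut-off function of $(s,|z|)$. We obtain $g$-invariant
functions $\bar u_s$ on all of $\tilde N$, with $\del_\theta\bar u_s<m$, which are
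equal to $u_s$ near $\del\tilde N$ and for $s\in\del\DD^k$. The maps
$(z,\theta)\mapsto(z,\theta-\bar u_s/m)$ descend to fiber-preserving
diffeomorphisms $f_s$ of $N$, and $(f_s)_*\xi_s=\zeta$ near $\del N$ and for
$s\in\del\DD^k$.

The radial vector field preserves $\zeta$. The associated dividing set of
$\del N$ is $\{\cos(\arg z+m\theta)=0\}$, which consists of two curves, each
meeting a meridian once. By Theorem~\ref{thm:input}, the family $(f_s)_*\xi_s$
contracts to $\zeta$. Pulling this contraction back by $f_s$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:index}
Let $D_1,\dots,D_l$ be disjoint disks which together contain all cone points. If
$\eta\in\X_d$ is fibered with degree $m$ near $O\setminus\bigcup\Int D_j$, then
all its indices vanish and $m=d$.
\end{proposition}

\begin{proof}
Let $n_j$ be the index on $D_j$ and $p_j$ the order of its cone point. Take an
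orbifold covering $\hat O\to O$, of finite degree $\nu$, by a closed oriented
surface. The induced circle bundle has a section away from a point $y$, which we
choose outside the preimages of the disks. Let $e$ be the index of this section at
$y$. Along the section, $\eta$ defines a field of cooriented lines on the
complement in $\hat O$ of $y$ and of the preimages of the disks. This field has
index $-me$ around $y$, and index $n_j$ around each of the $\nu/p_j$ disks above
$D_j$. The Poincar\'e--Hopf formula gives
\[ \nu\chi(O)=-me+\nu\sum_j n_j/p_j . \]
The same computation for an element of $\X_*$ gives $\nu\chi(O)=-de$. Hence
\begin{equation}\label{eq:index}
\sum_j \frac{n_j}{p_j}=\Bigl(1-\frac md\Bigr)\chi(O).
\end{equation}
By Lemma~\ref{lem:bennequin}, all $n_j$ are nonpositive and $m\ge d$, so the
right-hand side is nonnegative. Therefore all $n_j$ vanish. Now
Lemma~\ref{lem:fill} with $k=0$ shows that $\eta\in\X_m$, and so $m=d$.
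\end{proof}

\subsection{Annuli}\label{ss:annuli}

\begin{lemma}\label{lem:straight}
Let $W\subset O^\circ$ be open and let $L\subset V_W$ be a Legendrian circle for
$\eta$. Suppose that $L$ is isotopic in $V_W$ to the fiber over a point $y$, with
twisting number $-m<0$. Then some isotopy over $W$ makes $\eta$ fibered near $y$
with degree $m$.
\end{lemma}

\begin{proof}
Put a fibered structure of degree $m$ near the fiber over $y$. The Legendrian
neighborhood theorem gives a contact embedding of a tube around this fiber onto a
neighborhood of $L$. As the twisting numbers agree, this embedding respects the
framings, so it is isotopic to the inclusion in $V_W$. Extend the reverse isotopy
to $V_W$ with compact support.
\end{proof}

We recall what we need from convex surface theory \cite{Gir91,Gir00,Hon}. Let $A$
be an annulus with Legendrian boundary in a tight contact manifold, and assume
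that, near $\del A$, its characteristic foliation consists of circles parallel to
the boundary crossed by arcs of singularities. The isotopies below are supported
away from $\del A$, in any prescribed neighborhood of $A$.
\begin{enumerate}
\item A small isotopy makes $A$ convex. Its dividing set $\Gamma$ can be chosen
to extend a standard one near $\del A$, and has no contractible closed component.
\item Any foliation divided by $\Gamma$, and equal to the characteristic foliation
near $\del A$, becomes the characteristic foliation after an isotopy. In
particular, a curve $\gamma$ transverse to $\Gamma$ can be made Legendrian if
every component of $A\setminus(\Gamma\cup\gamma)$ is adjacent to $\Gamma$. Its
twisting relative to $A$ is then $-\frac12\#(\gamma\cap\Gamma)$.
\item If two contact structures agree near $\del A$ and induce the same foliation
on $A$, an isotopy makes them agree near $A$.
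\end{enumerate}

\begin{lemma}\label{lem:arc}
Let $a\subset O^\circ$ be an embedded compact arc and $W$ an open set containing
its interior. Suppose that $\eta\in\X$ is fibered with degree $m$ near both ends
of $a$. Then some isotopy over $W$ makes $\eta$:
\begin{itemize}
\item either fibered with degree $m$ near $a$;
\item or fibered with degree less than $m$ near an interior point of $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose coordinates $(x,y,\theta)$ in which the annulus $A=V_a$ is
$\{0\le x\le1,\ y=0\}$. Near $\del A$, the structure has the form \eqref{eq:phi}
with $p=1$. There, the characteristic foliation is defined by $\cos\phi\,dx$ and
divided by the $2m$ arcs $\{\sin\phi=0\}$. After an isotopy over $W$, the annulus
is convex and its dividing set $\Gamma$ extends these arcs.

Let $2m'\le2m$ be the number of components of $\Gamma$ joining the two boundary
circles. Some core circle $\gamma$ of $A$ meets $\Gamma$ in exactly $2m'$ points.
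Since $\Gamma$ reaches both boundary circles, fact 2 applies to $\gamma$ and makes
it Legendrian with twisting number $-m'$. Lemma~\ref{lem:bennequin} gives
$m'\ge d>0$. If $m'<m$, Lemma~\ref{lem:straight} yields the second alternative.

If $m'=m$, then $\Gamma$ consists of $2m$ arcs crossing $A$. After an isotopy
preserving $A$, they are transverse to the fibers. We can then extend $\phi$ from
a neighborhood of $\del A$ to a neighborhood of $A$, so that $\del_\theta\phi<0$
and $\Gamma=A\cap\{\sin\phi=0\}$. The resulting fibered structure equals $\eta$
near $\del A$ and induces on $A$ a foliation divided by $\Gamma$. Facts 2 and 3
yield the first alternative.
\end{proof}

\subsection{The space of contact structures}\label{ss:main}

Let $Z\subset O^\circ$ be a non-empty compact subsurface, possibly with corners. A
\emph{cut system} for $Z$ is a collection of disjoint arcs in $O^\circ$, properly
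embedded in $O\setminus\Int Z$, which cut $O\setminus\Int Z$ into disks with at
most one cone point each. Cut systems exist because every component of
$O\setminus\Int Z$ has non-empty boundary.

\begin{proposition}\label{prop:subsurface}
Every non-empty compact subsurface $Z\subset O^\circ$ is good.
\end{proposition}

\begin{proof}
We use induction on the least number $\kappa(Z)$ of arcs in a cut system. Consider
a relative family which is minimal near $Z$.

If $\kappa(Z)=0$, the family is minimal near the complement of the interiors of
finitely many disks disjoint from $Z$. Its indices vanish by
Proposition~\ref{prop:index}, and we apply Lemma~\ref{lem:fill} to each disk.

Otherwise, let $a$ be an arc of a smallest cut system. Take disjoint parallel
copies $a_0,\dots,a_{k+1}$ of $a$, with disjoint open neighborhoods $W_c$. Let $U$
be a collar of $\del\DD^k$ on which the family lies in $\X_*$, and set
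$C=\DD^k\setminus U$. No degree is less than $d$, so Lemma~\ref{lem:arc} provides,
for each $s\in C$ and $c\le k$, an isotopy over $W_c\setminus Z$ which makes
$\xi_s$ minimal near $a_c$. We apply Lemma~\ref{lem:patch} with $Y_{s,c}=a_c$.

The deformation is minimal near $Z$. On each set $U_i$, the new family is minimal
near $Z\cup a_{c_i}$. On $U$, it is minimal near $Z\cup a_{k+1}$, since nothing
has changed over $W_{k+1}$. These statements persist if each $a_c$ is replaced by
a thin enough strip $b_c$. Adding one or several of these strips to $Z$ cuts its
complement along $a$ and possibly creates new disks, so it lowers $\kappa$. By
induction, all the resulting subsurfaces are good, and Lemma~\ref{lem:nerve}
concludes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
If $\chi(O)\le0$, the inclusion $\CS_\pi(V)\to\CS(V)$ is a homotopy equivalence
onto a union of components.
\end{theorem}

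\begin{proof}
Since the spaces $\X_d$ are disjoint, it suffices to check the three conditions of
Proposition~\ref{prop:descent} for each $d$.

A family which is minimal near a finite set is minimal near a union of small
disks, so (a) follows from Proposition~\ref{prop:subsurface}. Any fiber has an
isotopic Legendrian approximation, so (b) follows from
Lemmas~\ref{lem:bennequin} and~\ref{lem:straight}.

For (c), choose a small disk $\Delta$ centered at $x$, contained in the interior
of $\Omega$ and missing the other points of $J$. Choose a cut system for $\Delta$
which avoids $J$, and take $k+1$ disjoint parallel copies of this system, also
avoiding $J$. Let $W_0,\dots,W_k\subset O^\circ\setminus J$ be disjoint
neighborhoods of these copies.

Suppose that $\eta\in\X$ is fibered over $\Omega$ with degree $m>d$, and fix $c$.
Apply Lemma~\ref{lem:arc} to each arc of the $c$-th system, using disjoint open
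subsets of $W_c\setminus\Delta$. If the first alternative held for every arc, the
composed isotopy would make $\eta$ fibered with degree $m$ near the union of
$\Delta$ and of the system. This is excluded by Proposition~\ref{prop:index}. So
the second alternative holds for some arc, which proves (c).
\end{proof}

\begin{corollary}\label{cor:circle}
Let $\xi\in\CS_\pi(V)$ have degree $d$. If $O$ is orientable, the loop
$(R_t)_*\xi$, $t\in[0,1/d]$, is a homotopy equivalence from the circle to the
component of $\xi$ in $\CS(V)$. Otherwise this component is contractible.
\end{corollary}

\begin{proof}
By the theorem, we may work in $\CS_\pi(V)$. Suppose that $O$ is oriented, and use
the metric defining $R_t$. Rotating the line $\pi_*\xi_v$ by an angle $u(v)$,
where $u\colon V\to\RR$, gives a plane field tangent to the fibers. The contact
condition is an affine inequality on the derivative of $u$ along the fibers, so it
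defines a convex set of functions. The component of $\xi$ in $\CS_\pi(V)$ is the
quotient of this set by the translations $u\mapsto u+2\pi j$, $j\in\ZZ$, and the
constant functions give the loop in the statement. If $O$ is not orientable, $u$
is a section of the pullback of the orientation line bundle of $O$. There is then
no nonzero constant section, and the component is the convex set itself.
\end{proof}

\subsection{Contact transformations}\label{ss:groups}

Let $\D(V)$ be the group of orientation-preserving diffeomorphisms of $V$ and
$\D_\pi(V)$ the subgroup of those sending fibers to fibers. We use two facts of
smooth topology.
\begin{itemize}
\item If $V$ is Haken or $\chi(O)<0$, the inclusion $\D_\pi(V)\to\D(V)$ is a
homotopy equivalence onto a union of components. If $\chi(O)<0$, it is a homotopy
equivalence. These results are stated in \cite{HKMR,MS} in terms of the quotient,
the space of Seifert fiberings.
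\item If $\chi(O)<0$, the identity component of $\D(V)$ is homotopy equivalent to
its subgroup $\{R_t\}$ when $O$ is orientable, and is contractible otherwise
\cite{MS}.
\end{itemize}
If $\chi(O)=0$ and $\CS_\pi(V)$ is not empty, the relation $\nu\chi(O)=-de$ shows
that the Euler number vanishes, so $V$ is Haken.

Put $\D_\pi(V;\xi)=\D_\pi(V)\cap\D(V;\xi)$. This group consists of the lifts to
$V$ of the transformations of $T_1^*O$ induced by diffeomorphisms of $O$. It is
therefore a finite covering of a union of components of $\D(O)$, and it is equal
to $\D(O)$ when $d=1$.

\begin{corollary}\label{cor:groups}
Let $\xi\in\CS_\pi(V)$. The inclusion $\D_\pi(V;\xi)\to\D(V;\xi)$ is a homotopy
equivalence onto a union of components. If $\chi(O)<0$, it is a homotopy
equivalence and both groups have contractible components.
\end{corollary}

\begin{proof}
By Gray's theorem, the orbit map $\D(V)\to\CS(V)$ of $\xi$ is a fibration over a
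union of components, with fiber $\D(V;\xi)$, see \cite[Section~1]{GM}. For a path
in $\CS_\pi(V)$, Gray's vector field is tangent to the fibers. Hence
$\D_\pi(V)\to\CS_\pi(V)$ is a fibration in the same sense, with fiber
$\D_\pi(V;\xi)$. Theorem~\ref{thm:main} compares the bases and the first fact
above compares the total spaces. The assertions about the inclusion follow from
the homotopy exact sequences.

Assume $\chi(O)<0$. By Corollary~\ref{cor:circle} and the second fact, the orbit
map from the identity component of $\D(V)$ to the component of $\xi$ is, up to
homotopy, either a map of degree $d$ between circles or a map between points. So
$\pi_k\D(V;\xi)=0$ for all $k\ge1$.
\end{proof}

\subsection{The torus case}

Let $\xi_d=\ker(\cos(2\pi dz)\,dx-\sin(2\pi dz)\,dy)$ on $\TT^3=\RR^3/\ZZ^3$, the
product $2\pi dz$ inside the trigonometric functions being that of $2\pi d$ and
$z$. The group $\pi_0\D(\TT^3;\xi_d)$ is described in \cite{GM}, and the next
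statement supplies the rest of the homotopy type.

\begin{corollary}\label{cor:torus}
Each component of the space of tight contact structures on $\TT^3$ is homotopy
equivalent to a circle. The inclusion of the torus of translations in $(x,y)$ into
the identity component of $\D(\TT^3;\xi_d)$ is a homotopy equivalence.
\end{corollary}

\begin{proof}
Every tight contact structure on $\TT^3$ is isomorphic to some $\xi_d$
\cite{Kan,Gir00}, so the first claim follows from Corollary~\ref{cor:circle}. The
identity component of $\D_\pi(\TT^3;\xi_d)$ covers that of $\D(\TT^2)$, which
retracts onto the translations \cite{EE}. The translations lift as a group, so
this covering is an isomorphism. Now apply Corollary~\ref{cor:groups}.
\end{proof}

\section{The sphere case}\label{sec:sphere}

When $\chi(O)>0$, equation \eqref{eq:index} no longer forces $m=d$, and the descent
along circle fibers stops. For $\RP^3$ we use instead the projective lines through
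a point.

View $\RP^3$ as the group of unit quaternions modulo $\pm1$, and let $v=[1]$. Each
imaginary unit quaternion $q$ defines a tight contact structure
$\xi^q=\ker\langle qx,dx\rangle$, and $\xi=\xi^i$ is the standard one. Denote by
$\T$ the space of tight contact structures on $\RP^3$.

\begin{theorem}\label{thm:sphere}
The maps $\Sph^2\to\T$, $q\mapsto\xi^q$, and $\U(2)/\{\pm1\}\to\D(\RP^3;\xi)$ are
homotopy equivalences.
\end{theorem}

Evaluation at $v$ is a map from $\T$ to the sphere of cooriented planes at $v$. It
is a fibration, being equivariant under the rotations around $v$, and
$q\mapsto\xi^q$ is a section. For the first claim, we must therefore prove that
the fiber $\T_v$ through $\xi$ is weakly contractible.

\subsection{An interval bundle}

Away from $v$ and from one line through $v$, use the coordinates
\[ x=\Bigl[\cos\tau+\frac{\sin\tau}{\sqrt{1+h^2}}\,
   (h\,i+\cos\vartheta\,j+\sin\vartheta\,k)\Bigr],\qquad 0<\tau<\pi, \]
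subject to the identification
$(\vartheta,h,\tau)\sim(\vartheta+\pi,-h,\pi-\tau)$. Let $B_\eps$ be the closed
ball of radius $\eps<\pi/4$ around $v$. Projection from $v$ makes
$M=\RP^3\setminus\Int B_\eps$ an interval bundle over $P=\RP^2$, with fiber
coordinate $\tau\in[\eps,\pi-\eps]$.

Along the M\"obius band $\{h=0\}$, the form $\langle ix,dx\rangle$ is equal to
$\sin\tau$ times the positive contact form
\[ \alpha_0=\cos\tau\,dh+\sin\tau\,d\vartheta . \]
The linear interpolation between the two forms is therefore contact near the band.
Moser's method gives a $C^0$-small isotopy, supported near $M\cap\{h=0\}$, which
takes $\xi$ to a structure $\xi'$ equal to $\ker\alpha_0$ on
$M\cap\{|h|\le\delta\}$ for some $\delta>0$. We take $\delta<\tan\eps$.

We will apply Section~\ref{sec:families} to the bundle $M\to P$, with
$P^\circ=\{|h|<\delta\}$ in the role of $O^\circ$. Let $\X$ be the space of
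structures on $M$ which are equal to $\xi'$ near $\del M$ and which, extended by
$\xi'$, are tight on $\RP^3$. By Gray's theorem it is a union of components. Let
$\X_*=\{\xi'\}$. Where $\eta\in\X$ is fibered over an open subset of $P^\circ$, we
have
\[ \eta=\ker(\cos\phi\,dh+\sin\phi\,d\vartheta),\qquad \del_\tau\phi>0, \]
with $\phi=\tau$ near $\tau=\eps$ and $\phi=\tau+(m-1)\pi$ near $\tau=\pi-\eps$.
The positive odd integer $m$ is the \emph{degree}, and $d=1$. The proof of
Lemma~\ref{lem:straight} applies, relative to the ends, to Legendrian arcs which
coincide with a fiber near $\del M$ and whose twisting is that of a fibered
structure.

By a \emph{line} we mean a projective line contained in $P^\circ$, that is, a
graph $h=A\cos(\vartheta-\vartheta_0)$ with $0\le A<\delta$. Infinitely many lines
pass through each point of $P^\circ$. On the M\"obius band lying over a line, a
fibered structure induces the foliation
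\[ \sin\psi\,d\vartheta=0,\qquad\text{where}\quad
   \psi=\phi+\arctan(dh/d\vartheta). \]
Since $|dh/d\vartheta|<\tan\eps$, we have
\begin{equation}\label{eq:ends}
0<\psi<\pi/2 \ \text{ at } \tau=\eps,\qquad
m\pi-\pi/2<\psi<m\pi \ \text{ at } \tau=\pi-\eps .
\end{equation}

\begin{lemma}\label{lem:rect}
Lemma~\ref{lem:arc} holds for $M\to P$ and for every arc $a$ contained in a line.
\end{lemma}

\begin{proof}
Now $A=M_a$ is a rectangle, and $\eta$ is tangent to the fibers near $\del A$.
There, the singular arcs are $\{\sin\psi=0\}$ and the foliation is divided by
$\{\cos\psi=0\}$. By \eqref{eq:ends}, this dividing set has $m$ endpoints on each
of the two Legendrian sides, and misses the two sides lying in $\del M$.

The foliation is transverse to the latter sides. Again by \eqref{eq:ends}, its
leaves enter $A$ through the side in the positive region and leave through the side
in the negative region. These sides thus behave like a source and a sink and create
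no retrograde connection. Equivalently, continuing $\psi$ across an abstract strip
closes $A$ up into an annulus as in Section~\ref{ss:annuli}, already in standard
form on the added strip. The three facts recalled there hold relative to that
strip: the perturbations in fact 1 take place in the interior of $A$, and Moser's
vector fields in facts 2 and 3 vanish wherever the data already agree.

Make $A$ convex. Its dividing set $\Gamma$ has no closed component. Let $m'$ be the
number of components of $\Gamma$ joining the two Legendrian sides; it is odd since
$m$ is. If $m'<m$, join the other two sides by an arc which coincides with a fiber
near its ends and meets $\Gamma$ in $m'$ points. Making this arc Legendrian and
straightening it gives a fibered structure of degree $m'$ near a point. If $m'=m$,
make $\Gamma$ transverse to the fibers and extend $\psi$ over $A$ with
$\del_\tau\psi>0$ and $\Gamma=\{\cos\psi=0\}$. Facts 2 and 3 then make $\eta$
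fibered near $a$.
\end{proof}

The next lemma takes the place of Proposition~\ref{prop:index}.

\begin{lemma}\label{lem:ot}
If $\eta\in\X$ is fibered near a line, its degree there is $1$.
\end{lemma}

\begin{proof}
Consider the annulus $\{\vartheta\in\RR/2\pi\ZZ,\ \eps\le\tau\le\pi-\eps\}$ which
doubly covers the M\"obius band over the line. The deck involution changes $\psi$
into $m\pi-\psi$. If $m\ge3$, the region $\{\psi\le\pi\}$ is disjoint from its
image, so it projects to an embedded collar of the boundary of the band. Adding the
flat disk in $B_\eps$ bounded by this boundary, we get an embedded disk which is
tangent to $\eta$ along its boundary $\{\psi=\pi\}$. This contradicts tightness.
\end{proof}

\begin{lemma}\label{lem:lines}
Every non-empty finite union $Z$ of lines and points of $P^\circ$ is good.
\end{lemma}

\begin{proof}
We use induction on the number of isolated points of $Z$. Consider a relative
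family which is minimal near $Z$.

Suppose that $Z$ is a union of lines. Let $\rho$ be a cut-off function on $P$,
equal to $1$ near $Z$ and supported where the family is minimal. Replacing $\phi_s$
by $(1-t\rho)\phi_s+t\rho\tau$, we deform the family until it is equal to $\xi'$
near $M_Z\cup\del M$. The complement of this set is a union of open balls. In each
of them, choose a smooth closed ball with convex boundary, large enough that the
family equals $\xi'$ outside a compact part of its interior. Then apply
Theorem~\ref{thm:input}.

Now let $x$ be an isolated point of $Z$. Choose a small convex disk $\Delta$ around
$x$ near which the family is minimal, and distinct lines $\ell_0,\dots,\ell_{k+1}$
through $x$. The arcs $a_c=\ell_c\setminus\Int\Delta$ have disjoint neighborhoods
$W_c$, and $Z$ subdivides each of them into finitely many subarcs. Applied to these
subarcs, Lemma~\ref{lem:rect} gives isotopies over $W_c\setminus(Z\cup\Delta)$ which
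make $\xi_s$ minimal near $a_c$. As in the proof of
Proposition~\ref{prop:subsurface}, we use Lemma~\ref{lem:patch} for $c\le k$ and
keep $a_{k+1}$ for a collar of $\del\DD^k$. The deformation is minimal near
$Z\cup\Delta$ and, locally in the parameter, the new family is minimal near one of
the sets $Z\cup\ell_c$. Any non-empty union of these sets has fewer isolated points
than $Z$, so Lemma~\ref{lem:nerve} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}

We first check the conditions of Proposition~\ref{prop:descent}. Condition (a) is
contained in Lemma~\ref{lem:lines}. For (b), approximate a fiber, relative to its
ends, by a Legendrian arc. Stabilize this arc until its twisting is that of a
fibered structure, and straighten it.

For (c), choose $k+1$ distinct lines $\ell_c$ through $x$ which miss the other
points of $J$, and a small convex disk $\Delta$ around $x$ in the interior of
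$\Omega$. Let $W_c\subset P^\circ\setminus J$ be disjoint neighborhoods of the arcs
$\ell_c\setminus\Int\Delta$. If $\eta$ is fibered over $\Omega$ with degree $m>1$,
apply Lemma~\ref{lem:rect} to the $c$-th arc and the open set
$W_c\setminus\Delta$. Lemma~\ref{lem:ot} rules out the first alternative, so the
second one holds. We conclude that $\X$ is weakly contractible.

Now consider a map from a sphere to $\T_v$. By the parametric Darboux theorem, it
can be deformed in $\T_v$ until all the structures are equal to $\xi$ on
$B_{2\eps}$, for some small $\eps$. For this $\eps$, push the family by the small
isotopy taking $\xi$ to $\xi'$, which is the identity near $v$. All the structures
become equal to $\xi'$ near $B_\eps$, so the family now lies in $\X$, where it is
contractible. Hence $\T_v$ is weakly contractible and $\Sph^2\to\T$ is a homotopy
equivalence.

Finally, R.~Bamler and B.~Kleiner \cite{BK} proved that the inclusion
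$\SO(4)/\{\pm1\}\to\D(\RP^3)$ is a homotopy equivalence. The first group acts
transitively on the sphere of structures $\xi^q$, and the stabilizer of $\xi$ is
$\U(2)/\{\pm1\}$. Comparing this orbit map with the fibration $\D(\RP^3)\to\T$
gives the second claim. \qed

\end{document}
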